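\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Qset}{\mathbb{Q}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Cset}{\mathbb{C}}
\def\GL{{\rm GL}}
\def\Hom{{\rm Hom}}
\def\Ind{{\rm Ind}}
\def\Spec{{\rm Spec}\,}
\def\Ann{{\rm Ann}}
\def\osc{{\rm osc}}
\def\tr{{\rm tr}\,}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cS{{\mathcal S}}
\def\fo{{\mathfrak o}}
\def\fm{{\mathfrak m}}
\def\one{{\mathbf 1}}

\begin{document}
\title{Invariant norms and $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be an extension of $\Qset_p$ of degree $d$. We ask which smooth representations of $\GL(n,F)$, with $p$-adic coefficients, carry an invariant norm. For generic representations the expected answer is a system of inequalities. We show that degenerate representations obey a quantization rule. A representation induced from a character $\chi\circ\det$ of $\GL(n-r,F)$ and any representation of $\GL(r,F)$ has a real slope $\alpha=-v(\chi(p))$. If a given slope admits invariant norms for arbitrarily large $n$, then these norms produce a $p$-divisible group of dimension $\alpha$, and so $\alpha$ is one of $0,1,\ldots,rd$. For $r=1$ we prove the converse in every rank. This gives an exact criterion for the corresponding degenerate principal series, for each slope and all large $n$.

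The main tool is a non-archimedean form of de Finetti's theorem. A second argument, by $p$-adic interpolation, gives an explicit gap in the set of slopes for all $n\ge4$.
\end{abstract}

\section{Introduction}

Aubert, Baum and Plymen \cite{ABP} identify the Kazhdan-Lusztig parameters \cite{KL} with the points of an extended quotient $T/\!/W$. A twisted form of this description is now known for every Bernstein component of every reductive $p$-adic group \cite{Sol}. The next problem is to locate the unitary representations inside these varieties. Over $\Cset$, the Barbasch-Moy theorem \cite{BM} reduces the Iwahori-spherical case to a question about the affine Hecke algebra. We consider the same problem with $p$-adic coefficients. Here a representation is called \emph{integral} if it has an invariant non-archimedean norm. Completions of integral representations are basic objects of the $p$-adic Langlands programme.

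Emerton \cite{E} found a necessary condition for integrality, consisting of inequalities on the exponents of the Jacquet modules. Dat \cite{D} classified the representations whose Hecke modules have stable lattices. For generic representations Emerton's condition is expected to be sufficient, see \cite{NS}; by \cite{H} this is closely tied to the conjecture of Breuil and Schneider \cite{BS}. For results in that direction see \cite{V,So,GK,CEG} and the recent preprint \cite{CC}. The Breuil-Schneider conjecture makes no prediction for irreducible non-generic representations. For $\GL(n)$, these fill an open dense part of every component of $T/\!/W$ but one, in the labelling of \S2.

Let $F$ be an extension of $\Qset_p$ of degree $d$. Let $I(\chi,\tau)$ be the representation of $\GL(n,F)$ induced, without normalization, from a character $\chi\circ\det$ of $\GL(n-r,F)$ and a representation $\tau$ of $\GL(r,F)$. Its \emph{slope} is the real number
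\[
\alpha=-v(\chi(p)),\qquad\text{where } v(p)=1.
\]
Theorem~\ref{thm:main} has two parts. First, if $\alpha\notin\{0,1,\ldots,rd\}$ and $n$ is large, then $I(\chi,\tau)$ is not integral, whatever $\tau$ may be. Second, if $r=1$ and $\alpha\in\{0,1,\ldots,d\}$, then every irreducible $I(\chi,\tau)$ with unitary central character is integral. For $r=1$, Emerton's inequalities hold throughout the annulus $0\le\alpha\le d$. \emph{As $n$ grows, the integral part of this annulus shrinks to $d+1$ circles, one for each dimension of a $p$-divisible group of height $d$.}

The first part is proved in \S4 by constructing the $p$-divisible group out of the norms. The key step says that a minimal symmetric family of norms on a tensor algebra is a tensor power. This is a non-archimedean analogue of de Finetti's theorem in the form given by St\o rmer \cite{St}. We apply it to the Schr\"odinger representation of a Heisenberg group, whose $p$-adic norms were studied by Ophir and de Shalit \cite{OS} and by Ophir \cite{O}. The argument is purely local.

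The bound on $n$ in \S4 is not effective, and it depends on the distance from $\alpha$ to the integers. In \S5 we show that, for $r=1$ and every $n\ge4$, the slopes in $(0,\frac12)$ and in $(d-\frac12,d)$ do not occur. For $F=\Qset_p$ this makes the criterion uniform in $\alpha$. For $r>1$ we prove only necessity, together with the fact that each of the integers $0,\ldots,rd$ occurs.

Among the examples in \S6 is a single Kazhdan-Lusztig parameter which is integral over one field and not over another with the same residue field. So the Barbasch-Moy theorem has no $p$-adic counterpart.

\section{Extended quotients}

Write $\fo$ for the integers of $F$, $\varpi$ for a uniformizer, $q$ for the order of the residue field and $e$ for the ramification index. All valuations satisfy $v(p)=1$.

Our coefficient field $K\supset\Cset_p$ is algebraically closed and spherically complete, with $v(K^\times)=\Rset$ and with uncountable residue field $\kappa=\cO/\fm$. We put $|c|=p^{-v(c)}$. Norms and seminorms are ultrametric. The Hahn-Banach theorem holds over $K$, and every finite-dimensional normed space has an orthonormal basis \cite{Sc}. This choice of $K$ costs nothing. A representation over a complete subfield is integral if and only if its extension to $K$ is: one restricts the norm, or forms the tensor product norm.

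The \emph{reduction} of a normed space $(V,N)$ is the $\kappa$-vector space
\[
\overline V=\{x:N(x)\le1\}/\{x:N(x)<1\}.
\]
The reduction of a subspace embeds in $\overline V$. Vectors of norm $1$ are orthonormal exactly when their reductions are linearly independent.

Let $\cG=\GL(n,F)$, $T=(K^\times)^n$ and $W=S_n$. Then
\[
T/\!/W=\bigsqcup_w T^w/Z(w),
\]
with one $w$ of each cycle type. A point of this variety is a multiset of pairs $(z_i,n_i)$, where $z_i\in K^\times$ and $\sum n_i=n$. We compose the bijection of \cite{ABP} with the Zelevinsky involution \cite{Z}. The point then labels a constituent of the representation obtained by normalized induction from the characters $g\mapsto z_i^{\,e\,v(\det g)}$ of the groups $\GL(n_i,F)$. On an open dense subset of each component, this induced representation is irreducible. We are concerned with the components which have one long cycle, and with their ramified analogues.

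\section{The parameters for degenerate principal series}

Let $P\subset\cG$ be the upper parabolic subgroup with Levi factor $\GL(n-r,F)\times\GL(r,F)$. Let $\chi\colon F^\times\to K^\times$ be a smooth character and let $\tau$ be a non-zero smooth representation of $\GL(r,F)$. Using unnormalized smooth induction, set
\[
I(\chi,\tau)=\Ind_P^{\cG}\big((\chi\circ\det)\otimes\tau\big).
\]

\begin{defn}
The slope of $\chi$, and of $I(\chi,\tau)$, is $\alpha=-v(\chi(p))$.
\end{defn}

Thus $|\chi(y)|=p^{\alpha v(y)}$ for $y\in F^\times$. The normalized absolute value $|\cdot|_F$, viewed as a character with values in $\Qset^\times\subset K^\times$, has slope $d$. At a point of $T/\!/W$ containing the pair $(z,n-r)$, the slope is $rd/2-e\,v(z)$.

When $r=1$ and $\tau=\chi'$ is a character, the central character is $\zeta=\chi^{n-1}\chi'$. It is \emph{unitary} if $|\zeta|=1$. By \cite{Z}, $I(\chi,\chi')$ is reducible only if $\chi'/\chi$ is $1$ or $|\cdot|_F^{-n}$. For unitary $\zeta$ this can happen only at the slopes $0$ and $d$.

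We recall \emph{Emerton's condition} on a representation $\pi$ of finite length. Let $LU$ be a parabolic subgroup, $U_0\subset U$ a compact open subgroup, and $z$ an element of the centre of $L$ with $zU_0z^{-1}\subset U_0$. The condition is that, for all such choices,
\begin{equation}\label{eqn:Em}
[U_0:zU_0z^{-1}]\,\lambda\in\cO
\end{equation}
for every eigenvalue $\lambda$ of $z$ on the unnormalized Jacquet module $\pi_U$. Integral representations satisfy it \cite[Lemma 1.6]{E}.

\section{Main result}

\begin{thm}\label{thm:main}
Let $F$ be an extension of $\Qset_p$ of degree $d$.
\begin{enumerate}
\item[{\rm(1)}] Let $r\ge1$ and $\varepsilon>0$. There is an integer $n_0=n_0(F,r,\varepsilon)$ with the following property. If $n\ge n_0$ and $I(\chi,\tau)$ is integral, then its slope lies within $\varepsilon$ of one of the integers $0,1,\ldots,rd$.
\item[{\rm(2)}] Let $r=1$ and $n\ge2$. If $I(\chi,\chi')$ is irreducible, with unitary central character and with slope in $\{0,1,\ldots,d\}$, then it is integral.
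\end{enumerate}
In particular, fix $\alpha\in\Rset$. For all sufficiently large $n$, an irreducible $I(\chi,\chi')$ of slope $\alpha$ with unitary central character is integral if and only if
\[
\alpha\in\{0,1,\ldots,d\}.
\]
\end{thm}

Here is an outline. Lemma~\ref{lem:deg} collects the facts we need about finite flat group schemes. Lemmas~\ref{lem:FJ} and~\ref{lem:Z} transfer the problem to the tensor powers of a Schr\"odinger representation. Lemmas~\ref{lem:mult}--\ref{lem:tensor} form the de Finetti theorem. Lemmas~\ref{lem:Hopf} and~\ref{lem:dim} show that the unit ball of the resulting norm defines a $p$-divisible group, which gives (1). For (2) we run the construction backwards, and then pass to a quotient by the centre.

\medskip

Let $G=\Spec A$ be a finite flat commutative group scheme over $\cO$. Then $A$ is a lattice in the algebra of $K$-valued functions on the finite group $G(K)$. Let $\|\cdot\|_G$ be the norm with unit ball $A$. If $I$ is the augmentation ideal, write
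\[
\omega_G=I/I^2\simeq\bigoplus_i\cO/(a_i),\qquad \deg G=\sum_i v(a_i),
\]
as in \cite{F}. The following lemma is standard.

\begin{lem}\label{lem:deg}
\begin{enumerate}
\item[{\rm(1)}] The characteristic function of the origin has norm $p^{\deg G}$.
\item[{\rm(2)}] Let $0\to G'\to G\to G''\to0$ be exact. Pull-back of functions from $G''(K)$ to $G(K)$ is an isometry. Extension by zero from $G'(K)$ to $G(K)$ multiplies norms by $p^{\deg G''}$.
\end{enumerate}
\end{lem}

\begin{proof}
The elements of $A$ supported at the origin form the ideal $\Ann(I)$. Near the origin $G$ is a complete intersection, defined by equations $f_1,\ldots,f_s$ in coordinates $X_1,\ldots,X_s$ which generate $I$. Write $f_i=\sum M_{ij}X_j$. Comparison of the two Koszul complexes shows that $\det M$ generates $\Ann(I)$; see Tate's appendix to \cite{MR}. The matrix $M(0)$ presents $\omega_G$, so $v(\det M(0))=\deg G$. This is (1).

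The ring $A$ is finite locally free over $A''$, so $A''$ is a direct summand of $A$. This gives the isometry. By flatness and (1),
\[
\Ann_A(I''A)=\Ann_{A''}(I'')\,A=c\,\one_{G'(K)}A,\qquad v(c)=\deg G''.
\]
The left side consists of the elements of $A$ supported on $G'(K)$. Since $A\to A'$ is onto, the last assertion follows.
\end{proof}

Fix $r$. Put $E=F^r$ (column vectors) and $\Lambda=\fo^r$. Let $\cS_m$ be the space of locally constant compactly supported functions $E^m\to K$, where $E^m$ is viewed as the space of $r\times m$ matrices. Then $\cS_m=\cS_1^{\otimes m}$ has countable dimension. Let $\one_m\in\cS_m$ be the characteristic function of $\Lambda^m$.

Given $\alpha\in\Rset$, choose an unramified character $\chi_\alpha$ of slope $\alpha$. Let $J_m=J_m(\alpha)$ be the group of operators on $\cS_m$ generated by the translations, the multiplications by smooth characters of $E^m$, and the operators
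\begin{equation}\label{eqn:action}
(g\varphi)(x)=\chi_\alpha(\det g)\,\varphi(xg),\qquad g\in\GL(m,F).
\end{equation}
The group $J_m$ contains the permutations of the tensor factors, and $J_m\otimes J_{m'}\subset J_{m+m'}$. Translations and characters already act irreducibly on $\cS_m$; this is the Schr\"odinger representation. Hence a non-zero $J_m$-invariant seminorm is a norm. Define
\[
Z_m=\{\alpha\in\Rset:\ \cS_m\text{ has a $J_m(\alpha)$-invariant norm}\}.
\]

\begin{lem}\label{lem:FJ}
If $m=n-2r\ge1$ and $I(\chi,\tau)$ is integral, then its slope $\alpha$ lies in $Z_m$.
\end{lem}

\begin{proof}
Let $\bar n(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$ for $x\in E^{n-r}$, and fix a non-zero vector $u$ in $\tau$. Send $\varphi\in\cS_{n-r}$ to the element of $I(\chi,\tau)$ which is supported on the big cell and has the value $\varphi(x)u$ at $\bar n(x)$. The elements $\bar n(x)$ then act by translations, and ${\rm diag}(g,1)$ acts by $\varphi\mapsto\chi(\det g)\varphi(\,\cdot\,g)$. As $|\chi|=|\chi_\alpha|$, we obtain a norm $N$ on $\cS_{n-r}=\cS_m\otimes\cS_r$ which is invariant under translations and under~(\ref{eqn:action}).

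Let $\psi$ be a non-trivial smooth character of $F$. Let $\theta_k\in\cS_r$ be the function equal to $\psi(\tr y)$ on $p^{-k}\Lambda^r$ and to $0$ elsewhere. The norms
\[
N_k(\varphi)=N(\varphi\otimes\theta_k)/N(\one_m\otimes\theta_k)
\]
on $\cS_m$ are invariant under translations and under~(\ref{eqn:action}). Let $w$ be an $m\times r$ matrix. For given $\varphi$ and all large $k$, the unipotent substitution $(x,y)\mapsto(x,xw+y)$ carries $\varphi\otimes\theta_k$ to $\xi\varphi\otimes\theta_k$, where $\xi(x)=\psi(\tr xw)$. So $N_k(\xi\varphi)=N_k(\varphi)$ for large $k$. Every smooth character $\xi$ of $E^m$ arises in this way.

Each $\varphi\in\cS_m$ is a finite linear combination of translates of $\one_m$ multiplied by characters. Hence $N_k(\varphi)$ is bounded in $k$. Now $\limsup_kN_k$ is a $J_m$-invariant seminorm with value $1$ on $\one_m$.
\end{proof}

\begin{lem}\label{lem:Z}
The sets $Z_m$ are closed, and $[0,rd]\supset Z_1\supset Z_2\supset\cdots$. Each is stable under $\alpha\mapsto rd-\alpha$.
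\end{lem}

\begin{proof}
Put
\begin{equation}\label{eqn:U}
U_m(\varphi)=\inf\Big\{\max_i|c_i|:\ \varphi=\sum_ic_i\,g_i\one_m,\ c_i\in K,\ g_i\in J_m\Big\}.
\end{equation}
This is the largest invariant seminorm with value at most $1$ on $\one_m$. So $\alpha\in Z_m$ if and only if $U_m(\one_m)=1$. If this fails, there is a finite relation $\one_m=\sum c_i\,h_i\one_m(\,\cdot\,g_i)$, with $g_i\in\GL(m,F)$, with $h_i$ composed of a translation and a character, and with $|c_i|<p^{\alpha v(\det g_i)}$. These strict inequalities persist for nearby $\alpha$. So $Z_m$ is closed.

The map $\varphi\mapsto\varphi\otimes\one_1$ shows that $Z_{m+1}\subset Z_m$. Composition of a norm with the Fourier transform gives the symmetry, because the transform of $\varphi(\,\cdot\,g)$ is $|\det g|_F^{-r}\,\widehat\varphi(\,\cdot\,{}^tg^{-1})$. Finally, an invariant norm on $\cS_1$ satisfies
\begin{equation}\label{eqn:scale}
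N(\one_{p^k\Lambda})=p^{k\alpha}N(\one_\Lambda).
\end{equation}
Since $\one_\Lambda$ is a sum of translates of $\one_{p\Lambda}$, we get $\alpha\ge0$. By symmetry $\alpha\le rd$.
\end{proof}

From here to the end of Lemma~\ref{lem:dim}, we assume that $\alpha\in Z_m$ for all $m$. Let $\cS_0=K$, with its absolute value.

\begin{defn}
A symmetric family is a sequence of $J_m$-invariant seminorms on the spaces $\cS_m$, all denoted by $N$, such that
\[
N(\one_m)=1,\qquad N(x\otimes y)\le N(x)N(y)
\]
for all $m,m'\ge1$, $x\in\cS_m$ and $y\in\cS_{m'}$.
\end{defn}

The seminorms~(\ref{eqn:U}) form a symmetric family. The pointwise infimum of a chain of symmetric families is again one. By Zorn's lemma we may therefore fix a \emph{minimal} symmetric family $N$. Its members are norms. The next proof follows Berkovich's proof that the spectrum of a Banach ring is non-empty \cite[Theorem 1.2.1]{Be}.

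\begin{lem}\label{lem:mult}
We have $N(x\otimes y)=N(x)N(y)$.
\end{lem}

\begin{proof}
Let $\rho(x)=\lim_sN(x^{\otimes s})^{1/s}$. Invariance under permutations gives
\[
N\big((x+y)^{\otimes s}\big)\le\max_i N(x^{\otimes i})\,N(y^{\otimes(s-i)}),
\]
so $\rho$ is a seminorm. It also gives $\rho(x\otimes y)\le\rho(x)\rho(y)$. The seminorm $\rho$ is $J_m$-invariant, and $\rho(\one_m)=1$. Thus $\rho$ is a symmetric family with $\rho\le N$, and so $\rho=N$. In particular $N(x^{\otimes s})=N(x)^s$.

Suppose that $N(y)=1$ and that
\begin{equation}\label{eqn:nonnil}
N(\one_s\otimes y^{\otimes s})=1\quad\text{for all } s.
\end{equation}
The decreasing limit $N_y(x)=\lim_sN(x\otimes y^{\otimes s})$ is invariant and submultiplicative. By~(\ref{eqn:nonnil}), $N_y(\one_m)=1$. So $N_y=N$ by minimality, whence $N(x\otimes y)=N(x)$ for all $x$.

This applies to $y=\one_1$. For any $y$ of norm $1$ we then have $N((y\otimes\one_1)^{\otimes s})=N(y\otimes\one_1)^s=1$, which is~(\ref{eqn:nonnil}). The lemma follows by scaling.
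\end{proof}

The tensor product therefore makes $\overline\cS=\bigoplus_m\overline{\cS}_m$ into a graded $\kappa$-algebra in which products of non-zero homogeneous elements are non-zero. The group $J_m$ acts on $\overline{\cS}_m$, and $\overline{\cS}_m$ has at most countable dimension.

\begin{lem}\label{lem:comm}
Let $\bar a,\bar b\in\overline{\cS}_l$. If $\bar a\otimes\bar b=\bar b\otimes\bar a$, then $\bar a$ and $\bar b$ are linearly dependent.
\end{lem}

\begin{proof}
Suppose that they are independent, and choose lifts $a,b$. Put $c=a\otimes b-b\otimes a$, and choose $\eta\in(0,1)$ with $N(c)\le\eta$. Let $t\in\cO$ and $h=a-tb$. Then
\[
N(b)=N(h)=1,\qquad h\otimes b=b\otimes h+c.
\]
We first show that there are integers $m,M\ge1$ and an element $\bar y$ with
\begin{equation}\label{eqn:divide}
\overline{\one}_m\otimes\bar b^{\otimes M}=\bar y\otimes\bar h.
\end{equation}

For homogeneous $z$, let $N'(z)$ be the infimum of $\max_iN(x_i)\eta^{s_i}$ over all finite expressions
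\begin{equation}\label{eqn:expr}
z=\sum_ig_i(x_i\otimes h^{\otimes s_i}),\qquad s_i\ge0,
\end{equation}
with $g_i$ in the group $J$ of the appropriate degree. Then $N'$ is an invariant submultiplicative family of seminorms, $N'\le N$, and $N'(h)\le\eta<N(h)$. By minimality $N'$ is not a symmetric family. So $N'(\one_m)<1$ for some $m$. Choose $\delta<1$ larger than both $\eta$ and $N'(\one_m)$.

Let $D_s$ be the set of homogeneous $z$ having an expression~(\ref{eqn:expr}) with $s_i\le s$ and $N(x_i)\eta^{s_i}\le\delta$ for all $i$. Then $\one_m\in D_s$ for some $s\ge1$. The set $D_s$ is stable under tensoring with $b$, and its elements have norm at most $\delta\eta^{-s}$. We claim that, for $s\ge1$ and $z\in D_s$,
\begin{equation}\label{eqn:swap}
z\otimes b^{\otimes s}=y\otimes h^{\otimes s}+z'\qquad\text{for some $y$ and some } z'\in D_{s-1}.
\end{equation}
It is enough to treat $z=g(x\otimes h^{\otimes s})$ with $N(x)\eta^s\le\delta$. The difference $h^{\otimes s}\otimes b^{\otimes s}-b^{\otimes s}\otimes h^{\otimes s}$ is a sum of permutations of the tensors
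\[
c^{\otimes i}\otimes b^{\otimes(s-i)}\otimes h^{\otimes(s-i)},\qquad 1\le i\le s.
\]
Tensor on the left with $x$ and apply $g\otimes1$. As $N(c)\le\eta$, each of these terms lands in $D_{s-1}$. So~(\ref{eqn:swap}) holds with $y=g(x\otimes b^{\otimes s})$.

Suppose now that $N(z)=1$ and $s\ge2$. Since $\delta\eta^{1-s}\ge1$, Lemma~\ref{lem:mult} and~(\ref{eqn:swap}) give
\[
N(y\otimes h)=N(y\otimes h^{\otimes s})\le\delta\eta^{1-s}.
\]
Hence $(y\otimes h)\otimes h^{\otimes(s-1)}$ lies in $D_{s-1}$, and so does $z\otimes b^{\otimes s}$, which again has norm $1$. Starting from $z=\one_m$, we descend in this way to $s=1$. One more use of~(\ref{eqn:swap}) gives $\one_m\otimes b^{\otimes M}=y\otimes h+z'$ with $N(z')\le\delta<1$. Then $N(y)=1$, and~(\ref{eqn:divide}) follows.

We finish with Amitsur's counting trick. Let $\bar t$ run through the uncountable field $\kappa$. Some pair $(m,M)$ occurs in~(\ref{eqn:divide}) for uncountably many $\bar t$. The corresponding elements $\bar y_{\bar t}$ lie in a space of countable dimension. So there is a non-trivial relation $\sum_{\bar t\in\Sigma}\gamma_{\bar t}\,\bar y_{\bar t}=0$ with $\Sigma$ finite. Multiply it on the right by the product of the commuting elements $\bar a-\bar t\,\bar b$, $\bar t\in\Sigma$. The result is
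\[
\overline{\one}_m\otimes\bar b^{\otimes M}\otimes Q(\bar a,\bar b)=0,\qquad
Q(X,Y)=\sum_{\bar t\in\Sigma}\gamma_{\bar t}\prod_{\bar u\in\Sigma,\ \bar u\ne\bar t}(X-\bar uY).
\]
The form $Q$ is non-zero, since $Q(\bar t,1)\ne0$ when $\gamma_{\bar t}\ne0$. It splits into linear factors over $\kappa$, and none of them vanishes at $(\bar a,\bar b)$. This contradicts Lemma~\ref{lem:mult}.
\end{proof}

\begin{lem}\label{lem:tensor}
If $f_1,\ldots,f_s\in\cS_1$ are orthonormal, then so are the tensors $f_i\otimes f_j\in\cS_2$.
\end{lem}

\begin{proof}
We show that multiplication $\overline{\cS}_l\otimes_\kappa\overline{\cS}_1\to\overline{\cS}_{l+1}$ is injective for all $l\ge1$. If not, take a relation
\[
\sum_{i=1}^k\bar c_i\otimes\bar u_i=0\quad\text{in }\overline{\cS}_{l+1},
\]
with $\bar c_i\in\overline{\cS}_l$ non-zero and $\bar u_i\in\overline{\cS}_1$ independent. Choose it with $k\ge1$ as small as possible, $l$ being allowed to vary. Multiply on the left by $\bar c_1$, and subtract the same relation with its first two blocks of $l$ factors interchanged:
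\[
\sum_{i=2}^k(\bar c_1\otimes\bar c_i-\bar c_i\otimes\bar c_1)\otimes\bar u_i=0.
\]
By minimality all the commutators vanish. Lemma~\ref{lem:comm} gives $\bar c_i=t_i\bar c_1$ with $t_i\in\kappa$ and $t_1=1$. Then $\bar c_1\otimes\sum t_i\bar u_i=0$, contrary to Lemma~\ref{lem:mult}.
\end{proof}

Let $V_k\subset\cS_1$ be the space of functions on $\Lambda/p^k\Lambda$, and let $A_k$ be its unit ball. By Lemma~\ref{lem:tensor}, the unit ball of $V_k\otimes V_k\subset\cS_2$ is $A_k\otimes_{\cO}A_k$. The next argument is modelled on the passage from a multiplicative unitary to a Hopf algebra \cite{BaS}.

\begin{lem}\label{lem:Hopf}
$A_k$ is a Hopf order in $V_k$. That is, $G_k=\Spec A_k$ is a finite flat commutative group scheme with $G_k(K)=\Lambda/p^k\Lambda$.
\end{lem}

\begin{proof}
The unit $\one_\Lambda$ of $V_k$ has norm $1$, and $A_k$ is stable under $x\mapsto-x$. The substitution $(x,y)\mapsto(x,x+y)$ lies in $J_2$. So it preserves $A_k\otimes A_k$, and
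\begin{equation}\label{eqn:shear}
\varphi'(x)\,\varphi(x+y)\in A_k\otimes A_k\qquad\text{for all }\varphi,\varphi'\in A_k.
\end{equation}
Taking $\varphi'=\one_\Lambda$, we see that $A_k$ is stable under the coproduct. Let $(u_i)$ be a basis of $A_k$, and write
\[
\varphi(x+y)=\sum_i\varphi_i(x)\,u_i(y).
\]
By~(\ref{eqn:shear}), $\varphi_iA_k\subset A_k$ for all $i$. Putting $y=-x$ shows that the constant function $\varphi(0)$ lies in $A_k$. Thus $\varphi(0)\in\cO$ for every $\varphi\in A_k$. Putting $y=0$ gives $\varphi=\sum u_i(0)\varphi_i$, and so $\varphi A_k\subset A_k$.
\end{proof}

\begin{lem}\label{lem:dim}
The $G_k$ form a $p$-divisible group of height $rd$ and dimension $\alpha$. In particular $\alpha$ is an integer.
\end{lem}

\begin{proof}
By~(\ref{eqn:scale}) and Lemma~\ref{lem:deg}(1), $\deg G_k=k\alpha$.

Let $G'=\Spec A'$ be the schematic closure of $p^l\Lambda/p^{k+l}\Lambda$ in $G_{k+l}$. By Lemma~\ref{lem:deg}(2), the ring of $G_{k+l}/G'$ is $A_{k+l}\cap V_l=A_l$. Consider the lattice of those elements of $A_{k+l}$ which are supported on $p^l\Lambda$. By the same lemma, it is a scalar multiple of $A'$. By invariance of $N$ under~(\ref{eqn:action}) with $g=p^{-l}$, it is also a scalar multiple of $A_k$, transported along $x\mapsto p^lx$. Two orders which are scalar multiples of each other are equal. So $x\mapsto p^lx$ extends to an isomorphism $G_k\simeq G'$. We obtain exact sequences
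\[
0\to G_k\to G_{k+l}\to G_l\to0
\]
which are the standard ones on $K$-points. Hence the $G_k$ form a $p$-divisible group of height $rd$.

Take $k=l=1$. Multiplication by $p$ on $G_2$ is the composite $G_2\to G_1\simeq G'\subset G_2$. So multiplication by $p$ on $\omega_{G_2}$ is the composite
\[
\omega_{G_2}\to\omega_{G'}\simeq\omega_{G_1}\to\omega_{G_2}.
\]
The first arrow is onto, and the last has cokernel $\omega_{G'}$. Therefore $\omega_{G_2}/p\,\omega_{G_2}\simeq\omega_{G_1}$. Write $\omega_{G_2}=\bigoplus_{i=1}^j\cO/(a_i)$ with $v(a_i)>0$. Since $p^2$ kills $G_2$, we have $v(a_i)\le2$. The equation $\deg G_2=2\deg G_1$ reads
\[
\sum_iv(a_i)=\sum_i2\min(v(a_i),1).
\]
For $0<x\le2$ one has $x\le2\min(x,1)$, with equality only at $x=2$. So every $v(a_i)$ equals $2$. Thus $\omega_{G_1}\simeq(\cO/p)^j$ and $\alpha=j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We have shown that $\bigcap_mZ_m\subset\{0,1,\ldots,rd\}$. Remove from each $Z_m$ the open $\varepsilon$-neighbourhood of this finite set. By Lemma~\ref{lem:Z} we obtain a decreasing sequence of compact sets with empty intersection. One of them is empty, say that of index $m_0$. By Lemma~\ref{lem:FJ}, we may take $n_0=m_0+2r$.
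\end{proof}

We turn to (2). Now $r=1$, and $\cS_n$ is the space of Schwartz functions on the row vectors $F^n$. Let $\chi$ have slope $j\in\{1,\ldots,d\}$, and let $\cG$ act on $\cS_n$ by
\begin{equation}\label{eqn:weil}
(g\varphi)(y)=\chi(\det g)\,\varphi(yg).
\end{equation}

By \cite[Theorem B]{SW}, $p$-divisible groups over $\cO_{\Cset_p}$ are equivalent to pairs consisting of a finite free $\Zset_p$-module (the Tate module) and a subspace of its extension to $\Cset_p$ (the Lie algebra, up to a Tate twist). Take the module $\fo$, and the sum of $j$ of the $d$ eigenlines in $\fo\otimes_{\Zset_p}\Cset_p$. After base change to $\cO$, we have a $p$-divisible group $H$ of dimension $j$, with an action of $\fo$ and with Tate module $\fo$. For $\fo$-lattices $L\supset L'$ in $F^n$, put
\[
G(L/L')=\ker\big(H\otimes_\fo L'\to H\otimes_\fo L\big).
\]
This group scheme is functorial in the pair $(L,L')$, and its group of $K$-points is $L/L'$. For $L\supset L'\supset L''$ there is an exact sequence
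\begin{equation}\label{eqn:exact}
0\to G(L'/L'')\to G(L/L'')\to G(L/L')\to0.
\end{equation}
Write $v(L)=v(\det g)$ if $L=\fo^ng$.

\begin{lem}\label{lem:NH}
For $\varphi\in\cS_n$ supported on $L$ and invariant under translation by $L'$, put
\[
N(\varphi)=p^{\,j\,v(L)}\,\|\varphi\|_{G(L/L')}.
\]
This is independent of $L$ and $L'$, and defines a $\cG$-invariant norm on $\cS_n$.
\end{lem}

\begin{proof}
The module $\omega_H$ is free of rank $j$, and $\varpi^e/p$ is a unit. So the determinant of $\varpi$ on $\omega_H$ has valuation $j/e$, and $\deg H[\varpi^s]=sj/e$. By the theory of elementary divisors,
\[
\deg G(L/L')=j\,\big(v(L')-v(L)\big).
\]
Independence of $L$ and $L'$ now follows from~(\ref{eqn:exact}) and Lemma~\ref{lem:deg}(2). By functoriality $N(\varphi(\,\cdot\,g))=p^{-j\,v(\det g)}N(\varphi)$, and this factor is $|\chi(\det g)|^{-1}$.
\end{proof}

Reductions are now taken with respect to this norm. Let $L_s=\varpi^s\fo^n$. For $s\le t$, let $\cS[s,t]\subset\cS_n$ be the space of functions on $L_s/L_t$.

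\begin{lem}\label{lem:width}
If a non-zero element $u$ of $\overline{\cS}_n$ lies in both $\overline{\cS[s,t']}$ and $\overline{\cS[s',t]}$, then $s\le t$.
\end{lem}

\begin{proof}
We may decrease $s'$ and increase $t'$ so that $s$ and $t$ lie between them. Up to scaling, $\overline{\cS[s',t']}$ is the ring $\overline A$ of the special fibre of $G(L_{s'}/L_{t'})$. As $u$ lies in $\overline{\cS[s,t']}$, it is killed by the ideal of the subgroup $G(L_s/L_{t'})$. So
\[
\dim_\kappa\overline Au\le[L_s:L_{t'}].
\]
On the other hand $u$ lies in the subring $\overline{A''}$ belonging to the quotient $G(L_{s'}/L_t)$. The ring $\overline A$ is locally free of rank $[L_t:L_{t'}]$ over $\overline{A''}$. So
\[
\dim_\kappa\overline Au=[L_t:L_{t'}]\,\dim_\kappa\overline{A''}u\ge[L_t:L_{t'}].
\]
The two inequalities give $s\le t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
If the slope is $0$, then $\chi$ and $\chi'$ are unitary and the supremum norm is invariant. Suppose that the slope is $j\ge1$.

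Let $\zeta=\chi^{n-1}\chi'$. Let $M\subset\cS_n$ be the non-zero $\cG$-submodule on which the central subgroup $\fo^\times$ acts by $\zeta$. Let $z$ be the operator given by the central element $\varpi$, and put $\Delta=z-\zeta(\varpi)$. We claim that
\begin{equation}\label{eqn:coinv}
M/\Delta M\simeq I(\chi,\chi').
\end{equation}
On the quotient of $\cS_n$ given by evaluation at $0$, the operator $z$ acts by $\chi(\varpi)^n$. This is not a unit, so $\Delta$ is invertible there. In forming $M/\Delta M$ we may thus restrict to functions supported on $F^n\setminus\{0\}$. Integration over $F^\times$ then identifies $M/\Delta M$ with the space of smooth functions $\varphi$ on $F^n\setminus\{0\}$ such that $\varphi(ty)=(\chi'/\chi)(t)\,\varphi(y)$. Sending $\varphi$ to the function $g\mapsto\chi(\det g)\,\varphi((0,\ldots,0,1)g)$ gives~(\ref{eqn:coinv}).

As $I(\chi,\chi')$ is irreducible, it remains to show that the quotient seminorm on $M/\Delta M$ is not zero. For non-zero $u\in\overline{\cS}_n$, consider all pairs $(s,t)$ with $u\in\overline{\cS[s,t]}$. By Lemma~\ref{lem:width} there is a largest $s=s(u)$ and a smallest $t=t(u)$ among them, and the \emph{width} $t(u)-s(u)$ is non-negative. Each of the conditions $s(u)\ge s$ and $t(u)\le t$ defines, with $0$ added, a subspace. The isometry $z$ lowers both $s(u)$ and $t(u)$ by $1$, and $\zeta(\varpi)$ is a unit. It follows that
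\[
\Delta u\ne0,\qquad s(\Delta u)=s(u)-1,\qquad t(\Delta u)=t(u).
\]
So $\Delta$ preserves norms, and it raises the width by $1$.

Choose $\varphi\in M$ of norm $1$ whose reduction has the least possible width. Then $\bar\varphi\notin\Delta\overline M$. Hence $N(\varphi-\Delta\varphi')=1$ for $\varphi'\in M$ with $N(\varphi')\le1$. If $N(\varphi')>1$, then $N(\varphi-\Delta\varphi')=N(\varphi')>1$. So $\varphi$ has quotient seminorm $1$.
\end{proof}

\begin{cor}\label{cor:Em}
Every $I(\chi,\chi')$ with unitary central character and slope $\alpha\in[0,d]$ satisfies Emerton's condition. If $\alpha$ is not an integer and $n$ is large enough in terms of $F$ and $\alpha$, it is irreducible and not integral.
\end{cor}

\begin{proof}
By the geometric lemma \cite{BZ}, the valuations of the numbers in~(\ref{eqn:Em}) are affine functions of the slopes of $\chi$ and $\chi'$. For unitary central character they are therefore affine functions of $\alpha$. By Theorem~\ref{thm:main}(2) they are non-negative at $\alpha=0$ and $\alpha=d$, and hence in between. The second assertion follows from \S3 and Theorem~\ref{thm:main}(1).
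\end{proof}

\section{Interpolation}

Near the two ends of the annulus, two tensor factors are enough.

\begin{thm}\label{thm:gap}
Let $n\ge4$. If $0<\alpha<\frac12$ or $d-\frac12<\alpha<d$, then no representation $I(\chi,\chi')$ of slope $\alpha$ is integral.
\end{thm}

By Lemmas~\ref{lem:FJ} and~\ref{lem:Z}, it is enough to show that $Z_2$ does not meet $(0,\frac12)$ when $r=1$. Suppose then that $0<\alpha<\frac12$ and that $N$ is a $J_2$-invariant norm on $\cS_2$. Let $L=\fo^2$, and scale so that $N(\one_L)=1$. The characteristic function of a coset of $p^kL$ has norm $p^{2\alpha k}$. For $t\in\fo$, that of a coset of the strip
\[
\{(x,y)\in L:\ x+ty\in p^k\fo\}
\]
has norm $p^{\alpha k}$. We will interpolate from strips to squares, and find that the norm of a square grows no faster than that of a strip.

The first step is the construction of Amice and V\'elu \cite{AV}. For $f\colon L\to K$, let $\osc_k(f)$ be the supremum of $|f(u)-f(u')|$ over $u-u'\in p^kL$. Suppose that $f$ is Lipschitz, so that
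\[
\|f\|_{\rm Lip}=\max\big(|f(0)|,\ \sup_{k\ge0}p^k\osc_k(f)\big)<\infty.
\]
Let $f_k\in\cS_2$ be the function on $L/p^kL$ obtained by evaluating $f$ at chosen coset representatives. Then $N(f_{k+1}-f_k)\le\osc_k(f)\,p^{2\alpha(k+1)}$. Since $2\alpha<1$, the $f_k$ converge in the completion of $\cS_2$. The limit $[f]$ does not depend on the representatives. It is linear in $f$, equals $f$ when $f$ is locally constant, and satisfies $N([f])\le p\,\|f\|_{\rm Lip}$. We have $[\xi f]=\xi[f]$ for smooth characters $\xi$. If $f(x,y)=g(x+ty)$, we may approximate along strips instead, with the same limit. This gives
\begin{equation}\label{eqn:strip}
N([f])\le\max\big(|g(0)|,\ \sup_{i\ge0}\osc_i(g)\,p^{\alpha(i+1)}\big).
\end{equation}

Choose a $\Zset_p$-basis of $\fo$, so that $L=\Zset_p^{2d}$ and $\Hom_{\Zset_p}(L,K)=K^{2d}$. Let $B_k\subset K^{2d}$ be the closed polydisc of radius $p^k$. Let $R_k\subset B_k$ consist of the elements of the form $(x,y)\mapsto\lambda(x+ty)$, with $\lambda\in\Hom_{\Zset_p}(\fo,K)$ and $t\in\fo$.

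\begin{lem}\label{lem:max}
There is an integer $c\ge0$, depending only on $F$, such that
\[
\sup_{B_{k-c}}|f|\le\sup_{R_k}|f|
\]
for every $k$ and every rigid analytic function $f$ on $B_k$.
\end{lem}

\begin{proof}
The embeddings $\sigma\colon F\to K$ form a basis of $\Hom_{\Zset_p}(\fo,K)$. Write a linear form on $L$ as $\sum_\sigma(a_\sigma\sigma(x)+a'_\sigma\sigma(y))$. The polydisc of radius $p^k$ in the coordinates $(a,a')$ lies between $B_{k-c_1}$ and $B_k$, for a constant $c_1$. Expand
\[
f=\sum_\nu a^\nu P_\nu\big((a'_\sigma/a_\sigma)_\sigma\big),
\]
where $\nu=(\nu_\sigma)$ is a multi-index and $P_\nu$ is a polynomial of degree at most $\nu_\sigma$ in the variable of index $\sigma$.

Let $C=\sup_{R_k}|f|$. The set $R_k$ contains the points with $|a_\sigma|\le p^k$ and $a'_\sigma=a_\sigma\sigma(t)$. By Cauchy's estimate,
\[
\big|P_\nu\big((\sigma(t))_\sigma\big)\big|\le C\,p^{-k|\nu|}\qquad\text{for all }t\in\fo.
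\]
The left side is the absolute value of a polynomial of degree at most $|\nu|$ in the $\Zset_p$-coordinates of $t$. By the Mahler expansion and the bound $|1/i!|\le p^i$, the coefficients of this polynomial have absolute value at most $Cp^{(1-k)|\nu|}$. Return to the variables $\sigma(t)$ by a fixed linear substitution. We find that the coefficients of $P_\nu$ have absolute value at most $Cp^{(c_2-k)|\nu|}$, for a constant $c_2$. So $|f|\le C$ on the polydisc of radius $p^{k-c_2}$ in the coordinates $(a,a')$. Take $c\ge c_1+c_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\mu$ be a linear form of norm at most $1$ on the completion of $\cS_2$. A point $z\in(1+\fm)^{2d}$ gives a character $u\mapsto z^u$ of $L$. The binomial function $\binom ui$, for a multi-index $i$, has Lipschitz norm at most $\max(1,|i|)$. So the Mahler series of $z^u$ converges in the Lipschitz norm, and
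\[
A(z)=\mu([z^u])=\sum_i\mu_i\,(z-1)^i,\qquad\mu_i=\mu\Big(\Big[\binom ui\Big]\Big),
\]
is an analytic function on the open polydisc $(1+\fm)^{2d}$.

For $k\ge0$, let $Y_k$ be the affinoid defined by $|z_s^{p^{k+2}}-1|\le p^{-2}$ for $1\le s\le2d$. These affinoids increase with $k$. The logarithm $Y_k\to B_k$ is a finite Galois covering, whose group $\Gamma_k$ consists of the points of order dividing $p^{k+2}$.

Let $z\in Y_k$ with $\log z\in R_k$, and let $g$ be the restriction of the character $z^u$ to $\fo\times0$. For some $t\in\fo$, the characters $z^u$ and $g(x+ty)$ have the same logarithm. So they differ by a smooth character. We have $\osc_i(g)\le1$ for all $i$, and $\osc_i(g)\le p^{k-i}$ for $i\ge k+2$. By~(\ref{eqn:strip}) and the invariance of $N$ under smooth characters,
\[
|A(z)|\le C_k:=p^{\alpha(k+3)}.
\]
Now consider the monic polynomial $\prod_{\gamma\in\Gamma_k}(X-A(\gamma z))$. Its coefficients are analytic functions on $B_k$. The $i$-th coefficient below the leading one is bounded by $C_k^i$ on $R_k$, and hence on $B_{k-c}$ by Lemma~\ref{lem:max}. So the roots are bounded by $C_k$ over $B_{k-c}$. Replacing $k$ by $k+c$, we conclude that
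\[
|A|\le C_{k+c}\quad\text{on }Y_k.
\]

Put $\rho=p^{-1/p^k}$. The inequality $v(w^p-1)\ge\min(p\,v(w-1),\,v(w-1)+1)$ shows that $Y_k$ contains the polydisc $|z_s-1|\le\rho$. Therefore $|\mu_i|\rho^{|i|}\le C_{k+c}$ for all $i$.

On $p^k$-periodic functions of one variable, the $p^k$-th power of the difference operator is divisible by $p$. So the $i$-th Mahler coefficient of $\one_{p^kL}$ has absolute value at most $p^{2d}\rho^{|i|}$. This Mahler series converges in the Lipschitz norm, and we obtain $|\mu(\one_{p^kL})|\le p^{2d}C_{k+c}$. As $\mu$ was arbitrary, the Hahn-Banach theorem yields
\[
p^{2\alpha k}=N(\one_{p^kL})\le p^{2d+\alpha(k+c+3)}.
\]
Since $\alpha>0$, this fails for large $k$.
\end{proof}

\begin{cor}
Let $F=\Qset_p$. There is an integer $n_0$, depending only on $p$, such that for $n\ge n_0$ an irreducible $I(\chi,\chi')$ is integral if and only if its central character is unitary and its slope is $0$ or $1$. For slopes other than $\frac12$, this holds for all $n\ge4$.
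\end{cor}

\begin{proof}
Slopes outside $[0,1]$ are excluded by Lemmas~\ref{lem:FJ} and~\ref{lem:Z}. Apply Theorem~\ref{thm:main} at the slopes $0$, $\frac12$ and $1$, and Theorem~\ref{thm:gap} elsewhere.
\end{proof}

\section{Examples}

\textsc{Example 1.} \emph{The group $\GL(4,\Qset_p)$.} Let $\chi$ and $\chi'$ be the unramified characters with
\[
\chi(p)=p^{-1/3},\qquad\chi'(p)=p.
\]
The representation $\pi=I(\chi,\chi')$ is irreducible and spherical, with trivial central character and slope $\frac13$. It lies on the component of $T/\!/W$ of cycle type $(3,1)$. By Corollary~\ref{cor:Em} it satisfies Emerton's condition, and by Theorem~\ref{thm:gap} it is not integral. So the gauge of the $\cO[\cG]$-module spanned by any non-zero vector vanishes. In other words, every non-zero vector generates the whole of $\pi$ over $\cO[\cG]$.

\bigskip

\textsc{Example 2.} \emph{One parameter and two fields.} Let $F'$ be a totally ramified cubic extension of $\Qset_p$. Let $\pi'=I(\chi,\chi')$ be the representation of $\GL(4,F')$ given by the unramified characters with
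\[
\chi(\varpi)=p^{-1/3},\qquad\chi'(\varpi)=p.
\]
The groups $\GL(4,\Qset_p)$ and $\GL(4,F')$ have the same Iwahori-Hecke algebra. The representations $\pi$ and $\pi'$ give the same module over it, and so have the same Kazhdan-Lusztig parameter. But $\pi'$ has slope $1$, and is integral by Theorem~\ref{thm:main}(2). Its norm comes from a one-dimensional $p$-divisible group of height $3$. Integrality is therefore not a property of the Hecke module. It sees the degree of $F$ as well as $q$.

\bigskip

\textsc{Example 3.} \emph{Every integer occurs.} Let $n>r$. Write an integer in $[0,rd]$ as $id+j$, with $0\le i\le r-1$ and $0\le j\le d$. Let $\pi_0=I(\chi_0,\chi')$ be an irreducible integral representation of $\GL(n-r+1,F)$ of slope $j$, as provided by Theorem~\ref{thm:main}(2). Let $\eta_1,\ldots,\eta_{r-1}$ be unitary characters of $F^\times$. The unnormalized induction of
\[
\eta_1\otimes\cdots\otimes\eta_i\otimes\pi_0\otimes\eta_{i+1}\otimes\cdots\otimes\eta_{r-1}
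\]
carries an invariant supremum norm. For $\eta_1,\ldots,\eta_{r-1}$ in general position it is irreducible, and its factors may be reordered \cite{Z}. Moving the long block to the front shows that it has the form $I(\chi_0|\cdot|_F^i,\tau)$. Its slope is $id+j$. So none of the integers in Theorem~\ref{thm:main}(1) can be omitted.

\end{document}
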